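\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper, margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Hilbert's tenth problem over infinite towers]{Hilbert's tenth problem over infinite towers of function fields with bounded root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Hilbert's tenth problem is undecidable over the maximal unramified extension of the function field of any curve in positive characteristic. The same is true of every algebraic extension with bounded root discriminant, over any field of constants. This covers maximal tame extensions with a given finite branch locus, class field towers, asymptotically good towers, and the perfect closures of all these fields. We also show that none of them is ample. The proof uses no definition of a valuation ring. It encodes equations in factorizations of self-adjoint additive polynomials, which we detect by Artin--Schreier equations.
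\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, $k$ an algebraically closed field of characteristic $p$, and $z$ a variable. For an algebraic extension $\cK$ of $k(z)$, possibly infinite or inseparable, put
\[
\gamma(\cK):=\sup_K\frac{g(K)}{[K:k(z)]}.
\]
Here $K$ runs over the finite separable extensions of $k(z)$ inside $\cK$, and $g(K)$ is the genus. We say that $\cK$ has \emph{bounded root discriminant} if $\gamma(\cK)<\infty$. The basic example is the maximal unramified extension of the function field of a curve.

For a field $\cF\supset\F_p(z)$, \emph{Hilbert's tenth problem over $\cF$} asks for an algorithm that decides whether a polynomial in several variables with coefficients in $\F_p[z]$ has a zero in $\cF$. Pheidas \cite{Ph} and Videla \cite{Vi} proved that there is none for $\F_q(z)$. Shlapentokh \cite{Sh} and Eisentr\"ager \cite{Ei} extended this to global function fields. Eisentr\"ager and Shlapentokh \cite{ES} treated all function fields not containing $\overline{\F}_p$; see \cite{BDD,Da} for refinements concerning the coefficients, and \cite{PV} for recent results on Diophantine sets over global function fields.

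Much less is known for infinite towers of curves. First-order undecidability has been proved for certain infinite extensions of $\F_p(z)$ in \cite{MSU,SS}. To our knowledge, neither the existential nor the first-order problem has been settled for the maximal unramified extension of a function field of genus at least $2$. The usual method meets two obstacles there. It needs an existential definition of a valuation ring, which comes from a nontrivial extension of the residue field, whereas here the residue fields are separably closed. It also needs a definition of Frobenius orbits, and the known ones depend on the genus, which is unbounded in the tower.

In this article we solve the problem for all fields of bounded root discriminant.

\subsection{Undecidability}

\begin{theorem}[Theorem \ref{main}]\label{intro1}
Assume that $\gamma(\cK)<\infty$. Then Hilbert's tenth problem is undecidable over every field $\cF$ with $\F_p(z)\subset\cF\subset\cK$.
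\end{theorem}

\begin{corollary}[Corollary \ref{examples}]
Let $K_0$ be the function field of a smooth projective geometrically connected curve over any field of characteristic $p$. Let $z\in K_0$ be a separating element and $Z$ a finite set of places. Let $K_Z$ be the maximal separable extension of $K_0$ that is unramified outside $Z$ and tame at $Z$. Then Hilbert's tenth problem is undecidable over every field between $K_0$ and the perfect closure of $K_Z$.
\end{corollary}

For $Z=\emptyset$, this says that no algorithm decides whether a family of varieties over a given curve acquires a rational section after a finite \'etale base change. Theorem \ref{intro1} also applies to the field of modular functions modulo $p$ of all levels prime to $p$, and to wildly ramified towers such as that of Garcia and Stichtenoth \cite{GS}. It allows $\cK$ to be finite over $k(z)$, which is the case left open in \cite{ES}, and it allows $\cK=\overline{\F}_p(z^{1/p^\infty})$.

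Some hypothesis on $\cK$ is necessary, since the problem is decidable over the algebraic closure of $k(z)$. Our method says nothing about characteristic $0$, or about the maximal abelian extension of $\F_p(z)$.

\subsection{A Uniform Reduction}
We deduce Theorem \ref{intro1} from a reduction that depends only on $p$ and on a bound for $\gamma(\cK)$. Let $\theta$ be another variable.

\begin{theorem}[Theorem \ref{reduction}]
Fix $p$ and an integer $c\geq1$. There is an algorithm that turns a finite system $\Sigma$ of polynomial equations over $\F_p[\theta]$ into a finite system $\Sigma^\sharp$ over $\F_p[z]$ such that, whenever $\gamma(\cK)\leq c$, the following are equivalent:
\begin{enumerate}
\item $\Sigma$ has a solution in $\F_p(\theta)$.
\item $\Sigma^\sharp$ has a solution in $\F_p(z)$.
\item $\Sigma^\sharp$ has a solution in $\cK$.
\end{enumerate}
\end{theorem}

The field $\F_p(\theta)$ is realized as a field of operators. Let $\tau$ be the Frobenius map, let $\ast$ be the involution of $\F_p(\tau)$ with $\tau^\ast=\tau^{-1}$, and put $\theta=\tau+\tau^{-1}$. The elements of $\F_p(\theta)$ parametrize the elements $U\neq1$ of $\F_p(\tau)$ with $U^\ast U=1$. Each such $U$ equals $F/(\tau^n-1)$ for some factorization
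\[
F^\ast F=(\tau^n-1)^\ast(\tau^n-1),\qquad F\in\F_p[\tau^{\pm1}].
\]
We represent $F$ by its value $F(t)$ at a fixed function $t$. The main work is to show that a fixed set of Artin--Schreier equations has essentially no other solutions, on all curves in the tower at once.

\subsection{Ample Fields}
A field is \emph{ample}, or \emph{large} in the terminology of Pop \cite{Po}, if every smooth curve over it with one rational point has infinitely many.

\begin{proposition}[Proposition \ref{ample}]
No field $\cF$ as in Theorem \ref{intro1} is ample.
\end{proposition}

\subsection*{Organization}
Section \ref{sec:adj} relates products of additive polynomials to Artin--Schreier classes. Section \ref{sec:height} defines Frobenius orbits and bounds heights, uniformly in a tower. Section \ref{sec:rigid} proves a criterion for a function to be an additive polynomial in $t$. Section \ref{sec:fact} applies it to factorizations, and Section \ref{sec:final} contains the proofs of the results above.

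\subsection*{Notation}
We write $\wp(u):=u^p-u$, and $E^{\perf}$ for the perfect closure of a field $E$. We fix an integer $c\geq1$ and a power $r=p^\rho$ of $p$ with
\[
r\geq 8c+9,
\]
and we put $\pi(X):=X^r-X$.

In Sections \ref{sec:adj}--\ref{sec:fact}, $K$ is a finite separable extension of $k(z)$, of genus $g$, and $L:=K^{\perf}$. The normalized valuation at a place $P$ of $K$ is $v_P$. For $f\in K$, we write $\deg f$ for the number of poles counted with multiplicity, and $\nu(f)$ for the number of distinct poles. We assume that
\[
g\leq c\deg z.
\]
Every $x\in L\setminus k$ can be written uniquely as $x=h^{p^l}$ with $h\in K\setminus K^p$ and $l\in\Z$. We call $h$ the \emph{separable root} of $x$ and put $\hgt(x):=\deg h$. For $x\in k$, we put $\hgt(x):=0$.

\section{Adjoints and Artin--Schreier Classes}\label{sec:adj}

For $x,y\in L$, write $x\sim y$ if $x-y\in\wp(L)$. Then $x^p\sim x$ for all $x$, and $x\sim0$ for $x\in k$.

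Since $X^p-X-w$ is separable, every field $E$ of characteristic $p$ satisfies
\begin{equation}\label{descent}
E\cap\wp(E^{\perf})=\wp(E).
\end{equation}
In particular, if $w\in K$ and $w\sim0$, then every pole of $w$ has order divisible by $p$. We use this fact repeatedly.

The ring $\Lambda:=\F_p[\tau^{\pm1}]$ acts on $L$ by $\tau(x)=x^p$. The \emph{adjoint} of $F=\sum a_i\tau^i$ is $F^\ast:=\sum a_i\tau^{-i}$.

\begin{definition}
For $x,y\in L$, let $[x,y]$ be the class of $(xy,\,xy^p)$ in $(L/\wp(L))^2$.
\end{definition}

This bracket is $\F_p$-bilinear. The first congruence in the next lemma is the standard property of the adjoint; see \cite[4.14]{Go} and \cite[Lemma 2.4]{ITT}. Ito, Takeuchi and Tsushima \cite{ITT} combine it with factorizations $F^\ast F$ to study the curves $u^p-u=xR(x)$ with $R$ additive. We use the same combination in Section \ref{sec:fact}.

\begin{lemma}\label{adj}
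The following hold in $L$, and likewise in any perfect field of characteristic $p$.
\begin{enumerate}
\item For $F\in\Lambda$, we have $F(x)y\sim xF^\ast(y)$ and $[F(x),y]=[x,F^\ast(y)]$. In particular, $[x^p,y^p]=[x,y]$.
\item If $[x_1,x_2]=[x_3,x_4]$, then $[x_2^p,x_1]=[x_4^p,x_3]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we may take $F=\tau^i$, and then $\tau^i(x)y=\tau^i\bigl(x\tau^{-i}(y)\bigr)$. For (ii), note that $[y^p,x]$ is $[x,y]$ with its two components interchanged.
\end{proof}

The bracket detects multiplication in $\Lambda$.

\begin{lemma}\label{pairing}
Let $t\in K$ have a simple pole. For $1\leq i\leq4$, let $F_i\in\Lambda$ and $x_i\in F_i(t)+k$. Put $D:=F_1^\ast F_2-F_3^\ast F_4$.
\begin{enumerate}
\item If $x_1x_2\sim x_3x_4$, then $D+D^\ast=0$.
\item If $[x_1,x_2]=[x_3,x_4]$, then $D=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $D=\sum D_i\tau^i$. By Lemma \ref{adj}(i), there is $b\in k$ with
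\[
0\sim tD(t)+bt\sim bt+D_0t^2+\sum_{i\geq1}(D_i+D_{-i})t^{1+p^i}.
\]
If $p=2$, replace $D_0t^2$ by $D_0t$. The right-hand side is then a polynomial in $t$ whose exponents are prime to $p$. If it were nonzero, it would have a pole of order prime to $p$. Hence $D_i+D_{-i}=0$ for $i\geq1$, and $2D_0=0$.

(ii) Applying (i) to both components gives $D+D^\ast=0$ and $\tau D+\tau^{-1}D^\ast=0$. So $(\tau-\tau^{-1})D=0$, and $\Lambda$ is a domain.
\end{proof}

\section{Frobenius Orbits and Heights}\label{sec:height}

\subsection{Frobenius Orbits}

\begin{lemma}\label{simple}
Let $s\in K\setminus K^p$ and $D\geq\max(\deg s,\deg z)$.
\begin{enumerate}
\item At most $(2c+2)D$ places of $K$ are ramified over $k(s)$.
\item If $D=\deg s$, then $\pi(s)$ has at least $(r-4c-4)D$ simple zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_P$ be the ramification index of $P$ over $k(s)$. The Hurwitz formula gives
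\[
\sum_P(m_P-1)\leq 2g-2+2\deg s\leq(2c+2)D.
\]
This proves (i), and shows that $\sum_{m_P>1}m_P\leq(4c+4)D$. Since $\pi$ is separable, a zero $P$ of $\pi(s)$ has order $m_P$. These orders add up to $r\deg s$, which gives (ii).
\end{proof}

The idea of defining Frobenius orbits by Artin--Schreier equations with simple poles is due to Pheidas \cite{Ph}. Definitions in higher genus were given in \cite{ES,Pa,Da}. The version below depends only on $c$.

\begin{proposition}\label{orbit}
Let $s,s'\in L$ with $\hgt(s)\geq\deg z$ and $\pi(s')\neq0$. Then $s'=\tau^n(s)$ for some $n\in\Z$ if and only if
\begin{equation}\label{orbiteq}
\frac1{\pi(s)}\sim\frac1{\pi(s')}\qquad\text{and}\qquad\frac s{\pi(s)}\sim\frac{s'}{\pi(s')}.
\end{equation}
\end{proposition}

\begin{proof}
Since $\pi\in\F_p[X]$, the classes in \eqref{orbiteq} do not change when $s$ or $s'$ is raised to the $p$-th power. This proves that \eqref{orbiteq} is necessary.

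Assume \eqref{orbiteq}. Replace $s$ by its separable root, and do the same for $s'$ if it is nonconstant. After interchanging them if needed, we have $D:=\deg s\geq\max(\deg s',\deg z)$. We show that $s=s'$.

Let $P$ be a simple zero of $\pi(s)$. The difference $1/\pi(s)-1/\pi(s')$ has no simple pole, so $\pi(s')$ vanishes at $P$. In particular, $s'$ is nonconstant. By Lemma \ref{simple}, at least $(r-6c-6)D$ places are simple zeros of both $\pi(s)$ and $\pi(s')$. At such a place, the two differences in \eqref{orbiteq} have at most a simple pole, so they are regular. Hence
\[
\frac{s-s'}{\pi(s')}=\Bigl(\frac s{\pi(s)}-\frac{s'}{\pi(s')}\Bigr)-s\Bigl(\frac1{\pi(s)}-\frac1{\pi(s')}\Bigr)
\]
is regular there, and $s-s'$ vanishes there. As $(r-6c-6)D>2D\geq\deg(s-s')$, we get $s=s'$.
\end{proof}

\subsection{Comparison of Heights}

\begin{proposition}\label{height}
If $x,y\in L$ and $x^{1+r}\sim y^{1+r}$, then
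\[
(r-2)\hgt(x)\leq(r+2)\hgt(y)+4g.
\]
\end{proposition}

\begin{proof}
We may assume that $x\in K\setminus K^p$, and that $y$ is constant or lies in $K\setminus K^p$. We use the standard description of an Artin--Schreier extension $\wp(u)=w$ of degree $p$ \cite[Proposition 3.7.8]{St}. It is unramified outside the poles of $w$. Over a pole of order $m$, its different has degree at most $(p-1)(m+1)$, with equality if $p\nmid m$.

Let $\wp(u)=x^{1+r}$ and $K':=K(u)$. The field $k(x,u)$ has degree $p$ over $k(x)$ and genus $(p-1)r/2$, and $K'$ is separable over it. We claim that
\begin{equation}\label{hur}
\bigl((p-1)r-2\bigr)\deg x\leq p(2g-2)+(p-1)(r+2)\deg y.
\end{equation}
If $K'=K$, then $[K:k(x,u)]=(\deg x)/p$, and \eqref{hur} follows from the Hurwitz formula.

Otherwise $[K':k(x,u)]=\deg x$, so the left-hand side of \eqref{hur} is at most $2g(K')-2$. The extension $K'/K$ is also generated by a root of $X^p-X-y^{1+r}$. Hence $2g(K')-2$ is at most the right-hand side.

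Dividing \eqref{hur} by $p-1$ gives the proposition.
\end{proof}

\section{A Criterion for Additivity}\label{sec:rigid}

\subsection{Setting and Statement}
From now on, put
\[
t:=\frac1{\pi(z)},\qquad d:=\deg t=r\deg z.
\]
Then $g\leq d$. By Lemma \ref{simple}(ii), the function $t$ has at least $d/2$ simple poles. At each of them the completion of $K$ is $k((1/t))$.

\begin{theorem}\label{rigid}
Let $H\geq4$, let $h,h'\in K\setminus K^p$, and let $\alpha,\beta\in\Z$. Assume the following:
\begin{enumerate}
\item Both $\deg h$ and $\deg h'$ lie between $d$ and $Hd$.
\item We have $h^{1+r}\sim R(t)$ for some polynomial $R\in k[X]$.
\item We have $[h,\tau^\alpha(t)]=[\tau^\beta(t),h']$ and $p^{\alpha-\beta}\geq(rH)^{12}$.
\end{enumerate}
Then $h\in F(t)+k$ and $h'\in F'(t)+k$ for some $F,F'\in\Lambda$.
\end{theorem}

The bound in (iii) does not involve $d$. This is what allows $K$ to vary in an infinite tower.

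Write $\dot f:=df/dt$. The kernel of this derivation on $K$ is $K^p$. The differential $df$ has at most $\deg f+\nu(f)$ poles, and $dt$ has at most $2g-2+2d\leq4d$ zeros. Therefore
\begin{equation}\label{D1}
\deg\dot f\leq\deg f+\nu(f)+4d.
\end{equation}
In particular, if $\deg f\leq Hd$ and $H\geq4$, then $\deg\dot f\leq3Hd$.

If $w=\wp(u)$ with $u\in K$, then $\dot w=-\dot u$, $\deg w=p\deg u$ and $\nu(w)=\nu(u)$. So \eqref{D1} gives
\begin{equation}\label{D2}
\deg\dot w\leq\tfrac12\deg w+\nu(w)+4d\qquad\text{for all }w\in K\text{ with }w\sim0.
\end{equation}

\subsection{Two Lemmas}

\begin{lemma}\label{balance}
Under assumptions \textup{(i)} and \textup{(iii)} of Theorem \ref{rigid}, we have $p^\alpha\geq(rH)^5$ and $p^{-\beta}\geq(rH)^5$.
\end{lemma}

\begin{proof}
Put
\[
(w_1,\sigma_1):=
\begin{cases}
(h\,t^{p^\alpha},\ p^\alpha d)&\text{if }\alpha\geq0,\\
(h^{p^{-\alpha}}t,\ p^{-\alpha}\deg h)&\text{if }\alpha<0.
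\end{cases}
\]
Then $w_1\in K$ and $w_1\sim h\,\tau^\alpha(t)$. Moreover,
\[
p^{|\alpha|}d\leq\sigma_1\leq p^{|\alpha|}Hd,\qquad\deg w_1\leq\sigma_1+Hd,\qquad|\deg\dot w_1-\sigma_1|\leq4Hd.
\]
Only the last inequality needs an argument. If $\alpha>0$, then $\dot w_1=t^{p^\alpha}\dot h$ with $\dot h\neq0$ and $\deg\dot h\leq3Hd$. If $\alpha<0$, then $\dot w_1=h^{p^{-\alpha}}$. If $\alpha=0$, then both $\deg\dot w_1$ and $\sigma_1$ are at most $4Hd$, by \eqref{D1}.

Define $(w_2,\sigma_2)$ in the same way from $(h',\beta)$. Then $w:=w_1-w_2\sim0$ and $\nu(w)\leq(2H+1)d$. By \eqref{D2},
\[
\sigma_1-\sigma_2-8Hd\leq\deg\dot w\leq\tfrac12(\sigma_1+\sigma_2)+(3H+5)d.
\]
Hence $\sigma_1\leq3\sigma_2+25Hd$, and so $p^{|\alpha|}\leq28Hp^{|\beta|}$. In the same way, $p^{|\beta|}\leq28Hp^{|\alpha|}$.

If $\alpha\beta\geq0$, these inequalities give $p^{\alpha-\beta}\leq28H$, contrary to (iii). Thus $\alpha>0>\beta$, and
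\[
\min(p^\alpha,p^{-\beta})^2\geq\frac{p^{\alpha-\beta}}{28H}\geq(rH)^{10}.\qedhere
\]
\end{proof}

\begin{lemma}\label{step}
Let $H\geq4$, and let $A\geq14pH$ be a power of $p$. Let $f\in K$ with $\deg f\leq Hd$, and let $G\in K^p$. If $[f,t^A]=[t,G]$, then $\dot f\in\F_p$.
\end{lemma}

\begin{proof}
Let $P$ be a simple pole of $t$, and put $e_P:=\max(0,-v_P(f))$. Write
\[
w:=ft^A-tG=\wp(u),\qquad u\in K.
\]
If $v_P(tG)<-A-e_P$, then $v_P(w)=v_P(tG)$ is negative and prime to $p$, which is impossible. So $v_P(w)\geq-A-e_P$, and $v_P(u)\geq-(A+e_P)/2$.

The derivation $d/dt$ does not decrease $v_P$, and $-\dot u=\dot w=t^A\dot f-G$. With $\varphi:=G/t^A$, we obtain
\[
v_P(\dot f-\varphi)\geq\frac{A-e_P}2.
\]
The second component of the bracket says that $ft^{pA}\sim tG^p$. The same argument then gives
\[
v_P(\dot f-\varphi^p)\geq\frac{pA-e_P}2\geq\frac{A-e_P}2.
\]
Since $\dot f^p-\dot f=(\dot f-\varphi)^p-(\dot f-\varphi^p)$, we conclude that $v_P(\dot f^p-\dot f)\geq(A-e_P)/2$ whenever $e_P\leq A$.

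Suppose that $\dot f^p-\dot f\neq0$. Counting its zeros at the simple poles of $t$, we find
\[
\frac12\Bigl(\frac{Ad}2-Hd\Bigr)\leq\deg(\dot f^p-\dot f)\leq3pHd.
\]
Thus $A\leq12pH+2H<14pH$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
Put $A:=p^\alpha$ and $B:=p^{-\beta}$. By Lemma \ref{balance}, both are at least $(rH)^5$. Assumption (iii) reads
\begin{equation}\label{start}
[h,t^A]=[t,h'^B].
\end{equation}
Choose a power $S=p^m$ with $(rH)^3\leq S\leq(rH)^4$, which is possible because $p\leq r$. Since $r\geq17$, we have $A/S\geq17H$ and $S>24H^2r^2$.

\medskip\noindent
\emph{Step 1: $h$ is additive up to an $S$-th power.}
For $0\leq i\leq m$, we construct $f_i\in K$ and $G_i\in K^p$ with
\[
\deg f_i\leq Hd,\qquad[f_i,t^{A/p^i}]=[t,G_i].
\]
Start with $f_0:=h$ and $G_0:=h'^B$. If $i<m$, then $A/p^i\geq pA/S\geq14pH$. Lemma \ref{step} shows that $a_i:=\dot f_i$ lies in $\F_p$. So $f_i=a_it+f_{i+1}^p$ for some $f_{i+1}\in K$, and $\deg f_{i+1}\leq(H+1)d/p\leq Hd$. By Lemma \ref{adj}(i), we can take $G_{i+1}:=G_i-a_it^{A/p^i}$.

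With $\eta:=f_m$, we arrive at
\[
h=F(t)+\eta^S,\qquad F:=\sum_{i<m}a_i\tau^i,\qquad a_0=\dot h\neq0.
\]
Some simple pole $P$ of $t$ satisfies $v_P(h)\geq-2H$, because $\deg h\leq Hd$. In $k((1/t))$, the series $\eta^S$ involves only exponents divisible by $S$, so it cancels no term of $F(t)$. Therefore $F(t)$ has degree at most $2H$ as a polynomial in $t$. It follows that
\begin{equation}\label{eta}
\deg\eta\leq\frac{3Hd}S.
\end{equation}

\medskip\noindent
\emph{Step 2: $\eta$ is constant.}
Let $\mathcal P$ be the set of simple poles of $t$ at which $\eta$ is regular. By \eqref{eta}, we have $|\mathcal P|\geq d/4$. For $P\in\mathcal P$, put $b_P:=\eta(P)^S$. Then
\[
v_P\bigl(h-F(t)-b_P\bigr)\geq S\geq2Hr,
\]
so $h^{1+r}-(F(t)+b_P)^{1+r}$ is regular at $P$. By Hensel's lemma, $k[[1/t]]\subset\wp\bigl(k((1/t))\bigr)$. Assumption (ii) now gives
\[
(F(t)+b_P)^{1+r}-R(t)\in\wp\bigl(k((1/t))\bigr).
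\]
This is a statement about a polynomial in $t$, so we may compare it for two places $P,P'\in\mathcal P$. Put $\delta:=b_P-b_{P'}$. Subtracting, we see that $\delta F(t)^r+\delta^rF(t)$ lies in $\wp\bigl(k((1/t))\bigr)$. By Lemma \ref{adj}(i) and \eqref{descent}, so does $F^\ast(\delta^{1/r}+\delta^r)\,t$. Hence
\[
F^\ast(\delta^{1/r}+\delta^r)=0.
\]
Since $F\neq0$, this equation has at most $2Hr^2$ solutions $\delta\in k$. So $\eta$ takes at most $2Hr^2$ values on $\mathcal P$. If $\eta$ were nonconstant, then \eqref{eta} would give
\[
\frac d4\leq|\mathcal P|\leq2Hr^2\deg\eta\leq\frac{6H^2r^2d}S,
\]
contradicting $S>24H^2r^2$. Thus $h=F(t)+b$ with $b\in k$.

\medskip\noindent
\emph{Step 3: the function $h'$.}
Put
\[
G:=h'^B-(\tau^\alpha F^\ast)(t)-b^{1/A}.
\]
Then $G\in K^S$, because $B\geq S$ and $A/(2H)\geq S$. By \eqref{start} and Lemma \ref{adj}(i), we have $tG\sim0$. Applying \eqref{D2} to $w=tG$ gives
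\[
\deg G\leq\tfrac12(\deg G+d)+(H+1)d+4d,
\]
that is, $\deg G\leq(2H+11)d$.

Suppose that $G\neq0$. At a simple pole $P$ of $t$, the valuation $v_P(tG)$ is prime to $p$, so it is not negative. Hence $v_P(G)$ is a positive multiple of $S$. This gives $\deg G\geq Sd/2>(2H+11)d$, a contradiction. Therefore $G=0$, and $h'\in(\tau^{\alpha+\beta}F^\ast)(t)+k$. \qed

\section{Equations for Factorizations}\label{sec:fact}

Put $M:=12\rho+26$, where $r=p^\rho$. For every power $Q>1$ of $p$, we then have
\begin{equation}\label{M}
Q^M\geq p^2(2rQ)^{12}.
\end{equation}
Consider the following conditions on unknowns $s_0,\dots,s_M,t_0,\dots,t_M,y$:
\begin{equation}\tag{B}\label{B}
\begin{gathered}
t_i\pi(s_i)=1,\qquad t_i\sim t,\qquad s_it_i\sim zt\qquad(0\leq i\leq M),\\
[t_i,t_{i+1}]=[t_0,t_1]\quad(1\leq i<M),\qquad y=t_1-t_0\neq0.
\end{gathered}
\end{equation}

\begin{lemma}\label{base}
The solutions of \eqref{B} in $L$ are exactly
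\[
s_i=\tau^{N+in}(z),\qquad t_i=\tau^{N+in}(t),\qquad y=Y(t),
\]
where $N,n\in\Z$, $n\neq0$, and $Y:=\tau^N(\tau^n-1)$.
\end{lemma}

\begin{proof}
By Proposition \ref{orbit}, the first line of \eqref{B} says that $s_i=\tau^{n_i}(z)$ and $t_i=\tau^{n_i}(t)$ for some $n_i\in\Z$. By Lemmas \ref{adj}(i) and \ref{pairing}(ii), the second line then says that $n_{i+1}-n_i=n_1-n_0\neq0$ for all $i$, and it determines $y$.
\end{proof}

Fix such a solution. Consider the following conditions on two more unknowns $x,x'$:
\begin{equation}\tag{F}\label{F}
\begin{gathered}
x^{1+r}\sim y^{1+r},\qquad x'^{\,1+r}\sim y^{1+r},\\
[x,t_M]=[t_0,x'],\qquad[x',t_M]=[t_0,x].
\end{gathered}
\end{equation}

\begin{theorem}\label{fact}
The following statements hold.
\begin{enumerate}
\item If $F\in\Lambda$ and $F^\ast F=Y^\ast Y$, then $x=F(t)$ and $x'=(\tau^{2N+Mn}F^\ast)(t)$ satisfy \eqref{F}.
\item If $x,x'\in L$ satisfy \eqref{F}, then $x=F(t)+b$ for some $b\in\F_{p^2}$ and some $F\in\Lambda$ with $F^\ast F=Y^\ast Y$.
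\end{enumerate}
\end{theorem}

\begin{proof}
Put $a:=Mn$.

(i) Let $F':=\tau^{2N+a}F^\ast$. By Lemma \ref{adj}(i), the four conditions follow from the identities
\[
F^\ast\tau^\rho F=F'^\ast\tau^\rho F'=Y^\ast\tau^\rho Y,\qquad F^\ast\tau^{N+a}=\tau^{-N}F',\qquad F'^\ast\tau^{N+a}=\tau^{-N}F.
\]

(ii) Put $Q:=p^{|n|}$ and $H:=2Q$. The separable root of $y$ is $\pm(t^Q-t)$, so $\hgt(y)=Qd$. We have $4g\leq2Qd$. Applying Proposition \ref{height} in both directions, we obtain
\[
d\leq\frac{r-4}{r+2}\,Qd\leq\hgt(x)\leq\frac{r+4}{r-2}\,Qd\leq Hd,
\]
and likewise for $x'$. Write $x=\tau^l(h)$ and $x'=\tau^{l'}(h')$, where $h,h'$ are the separable roots. Both $h^{1+r}$ and $h'^{\,1+r}$ are equivalent to $(t^Q-t)^{1+r}$. So assumptions (i) and (ii) of Theorem \ref{rigid} hold, for either order of $h$ and $h'$.

The last two conditions in \eqref{F} become
\[
[h,\tau^{N+a-l}(t)]=[\tau^{N-l'}(t),h'],\qquad[h',\tau^{N+a-l'}(t)]=[\tau^{N-l}(t),h].
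\]
Each has the form $[h_1,\tau^\alpha(t)]=[\tau^\beta(t),h_2]$, where $(h_1,h_2)$ is $(h,h')$ or $(h',h)$. The two values of $\alpha-\beta$ add up to $2a$. If $a>0$, one of them is at least $a$. If $a<0$, one of them is at most $a$, and Lemma \ref{adj} turns that relation into
\[
[h_2,\tau^{\beta-1}(t)]=[\tau^{\alpha+1}(t),h_1].
\]
In both cases we have a relation of the required form in which the difference of the exponents is at least $|a|-2$. By \eqref{M}, we have $p^{|a|-2}\geq(rH)^{12}$. Theorem \ref{rigid} therefore gives
\[
x=F(t)+b,\qquad x'=F'(t)+b'\qquad(F,F'\in\Lambda,\ b,b'\in k).
\]

Apply Lemma \ref{pairing}(i) to $x\cdot x^r\sim y\cdot y^r$. It gives
\[
(\tau^\rho+\tau^{-\rho})(F^\ast F-Y^\ast Y)=0,
\]
so $F^\ast F=Y^\ast Y$.

Finally, apply Lemma \ref{pairing}(ii) to $[x,t_M]=[t_0,x']$. It gives $F^\ast\tau^{N+a}=\tau^{-N}F'$, and hence $[F(t),t_M]=[t_0,F'(t)]$. Subtracting, we get $[b,t_M]=[t_0,b']$. A nonzero constant multiple of $t$ is not equivalent to $0$, so the two components give $\tau^{-a}(b)=b'$ and $\tau^{-a-1}(b)=\tau(b')$. Therefore $\tau^2(b)=b$.
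\end{proof}

\section{Undecidability and Applications}\label{sec:final}

\subsection{The Reduction}

\begin{theorem}\label{reduction}
There is an algorithm, depending only on $p$ and $c$, that turns a finite system $\Sigma$ of polynomial equations over $\F_p[\theta]$ into a finite system $\Sigma^\sharp$ over $\F_p[z]$ such that, whenever $\gamma(\cK)\leq c$, the following are equivalent:
\begin{enumerate}
\item $\Sigma$ has a solution in $\F_p(\theta)$.
\item $\Sigma^\sharp$ has a solution in $\F_p(z)$.
\item $\Sigma^\sharp$ has a solution in $\cK$.
\end{enumerate}
\end{theorem}

We first put $\Sigma$ in a normal form. Extend $\ast$ to $\F_p(\tau)$, and identify $\theta$ with $\tau+\tau^{-1}$. Then $\F_p(\theta)$ is the fixed field of $\ast$. Consider the group
\[
\mathcal U:=\{U\in\F_p(\tau)\mid U^\ast U=1\}.
\]

\begin{lemma}\label{normal}
From $\Sigma$ one can compute a finite set $\Sigma'$ of conditions on unknowns $U_0,\dots,U_m$ that is solvable in $\mathcal U$ if and only if $\Sigma$ is solvable in $\F_p(\theta)$. Each condition has one of the forms
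\[
U_0=1,\qquad U_i\neq1,\qquad U_iU_j=U_l,\qquad\sum_iC_iU_i=0\quad(C_i\in\F_p[\tau]).
\]
\end{lemma}

\begin{proof}
The maps
\[
\xi\longmapsto\frac{\xi-\tau}{\xi-\tau^{-1}},\qquad U\longmapsto\frac{\tau^{-1}U-\tau}{U-1}
\]
are mutually inverse bijections between $\F_p(\theta)$ and $\mathcal U\setminus\{1\}$. Substitute the second expression for each unknown of $\Sigma$, impose $U\neq1$, and clear denominators. This gives polynomial equations over $\F_p[\tau]$ in unknowns from $\mathcal U$. Every monomial in these unknowns again takes values in $\mathcal U$. Name each monomial by a new unknown, building it up by conditions $U_iU_j=U_l$, and use $U_0$ for the monomial $1$. The equations then become linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
The system $\Sigma^\sharp$ consists of \eqref{B}, of one copy of \eqref{F} for each pair of unknowns $(x_i,x_i')$ with $0\leq i\leq m$, and of the following translations of the conditions in $\Sigma'$:
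\[
\begin{array}{lcl}
U_0=1&\text{becomes}&x_0=y,\\[2pt]
U_i\neq1&\text{becomes}&(x_i-y)^{p^2}\neq x_i-y,\\[2pt]
U_iU_j=U_l&\text{becomes}&[x_i,x_l]=[y,x_j],\\[2pt]
\sum_iC_iU_i=0&\text{becomes}&\sum_iC_i(x_i)=0.
\end{array}
\]
An equality of brackets stands for two congruences. We write a congruence $w\sim w'$ as $w-w'=u^p-u$, and an inequation $w\neq w'$ as $(w-w')u=1$, each time with a new unknown $u$. After multiplying by $\pi(z)$ where needed, all coefficients lie in $\F_p[z]$.

\medskip\noindent
(i)$\Rightarrow$(ii). Let $(U_i)$ be a solution of $\Sigma'$ in $\mathcal U$, and let $D\in\Lambda\setminus\{0\}$ be a common denominator. Since $\tau$ is a unit of the finite ring $\Lambda/(D)$, there is $n\geq1$ with $D\mid\tau^n-1$. For $N\geq0$, take the solution of \eqref{B} in Lemma \ref{base}. Put $F_i:=U_iY\in\Lambda$, so that $F_i^\ast F_i=Y^\ast Y$, and define $x_i,x_i'$ as in Theorem \ref{fact}(i).

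Each of $F_i$ and $\tau^{2N+Mn}F_i^\ast$ is $\tau^N$ times an element of $\Lambda$ that does not depend on $N$. So for large $N$, all the $x_i$ and $x_i'$ lie in $\F_p(z)$.

If $U_i\neq1$, then $x_i-y$ is nonconstant. If $U_iU_j=U_l$, then $F_i^\ast F_l=Y^\ast F_j$, and hence $[x_i,x_l]=[y,x_j]$. The remaining translated conditions are clear. All the congruences involved come from Lemma \ref{adj}(i) or from $w^p\sim w$, so they hold in $\F_p(z)^{\perf}$. By \eqref{descent}, the auxiliary unknowns can be chosen in $\F_p(z)$.

\medskip\noindent
(ii)$\Rightarrow$(iii). This holds because $\F_p(z)\subset\cK$.

\medskip\noindent
(iii)$\Rightarrow$(i). A solution in $\cK$ generates a finite extension of $k(z)$. Let $K$ be its maximal separable subextension. Then $g(K)\leq c\deg z$, and the solution lies in $L=K^{\perf}$. By Lemma \ref{base} and Theorem \ref{fact}(ii),
\[
y=Y(t),\qquad x_i=F_i(t)+b_i,\qquad F_i^\ast F_i=Y^\ast Y,\qquad b_i\in\F_{p^2}.
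\]
Put $U_i:=F_i/Y\in\mathcal U$. We check that $(U_i)$ solves $\Sigma'$.

If $D\in\Lambda$ and $D(t)\in k$, then $D=0$. So $x_0=y$ gives $U_0=1$, and $\sum_iC_i(x_i)=0$ gives $\sum_iC_iU_i=0$. If $U_i=1$, then $x_i-y\in\F_{p^2}$, so the translated inequation forces $U_i\neq1$. If $[x_i,x_l]=[y,x_j]$, then $F_i^\ast F_l=Y^\ast F_j$ by Lemma \ref{pairing}(ii). This means $U_i^\ast U_l=U_j$, that is, $U_l=U_iU_j$.
\end{proof}

\subsection{Hilbert's Tenth Problem}
We use the following theorem of Pheidas \cite{Ph} for odd $p$ and Videla \cite{Vi} for $p=2$: no algorithm decides whether a finite system of polynomial equations with coefficients in $\F_p[\theta]$ has a solution in $\F_p(\theta)$.

\begin{theorem}\label{main}
Assume that $\gamma(\cK)<\infty$. Then Hilbert's tenth problem is undecidable over every field $\cF$ with $\F_p(z)\subset\cF\subset\cK$.
\end{theorem}

\begin{proof}
Choose an integer $c\geq\max(1,\gamma(\cK))$. By Theorem \ref{reduction}, a system $\Sigma$ is solvable in $\F_p(\theta)$ if and only if $\Sigma^\sharp$ is solvable in $\cF$. So the solvability of systems over $\cF$ is undecidable.

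To pass to a single equation, choose $e$ prime to $p$ with $(p-1)(e-1)/2>cp$. A root of $X^p-X-z^e$ generates a separable extension of $k(z)$ of degree $p$ and genus $(p-1)(e-1)/2$, so it does not lie in $\cK$. Hence, over $\cF$, a pair of equations $f_1=f_2=0$ is equivalent to $f_1^p-f_1f_2^{p-1}-z^ef_2^p=0$.
\end{proof}

\begin{corollary}\label{examples}
Hilbert's tenth problem is undecidable over every field between $\F_p(z)$ and $E^{\perf}$, in each of the following cases.
\begin{enumerate}
\item $E$ is the maximal separable extension of $K_0$ that is unramified outside $Z$ and tame at $Z$. Here $K_0$ is the function field of a smooth projective geometrically connected curve over a field $k_0$ of characteristic $p$, the element $z\in K_0$ is separating, and $Z$ is a finite set of places.
\item $E$ is the union of a tower $\F_q(z)\subset E_1\subset E_2\subset\cdots$ of finite separable extensions with constant field $\F_q$, in which $E_i$ has at least $\lambda g(E_i)$ rational places for a fixed $\lambda>0$.
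\end{enumerate}
\end{corollary}

\begin{proof}
Let $k$ be an algebraic closure of the constant field, and put $\cK:=(Ek)^{\perf}$. Then $\gamma(\cK)=\gamma(Ek)$. By the Hurwitz formula, $(g(K)-1)/[K:k(z)]$ does not decrease in finite separable extensions. So it suffices to bound this ratio on a cofinal family of finite subextensions $K$ of $Ek/k(z)$.

In case (i), let $K_1:=K_0k$, and let $Z_1$ be the set of its places over $Z$. For $K\supset K_1$, tameness gives
\[
2g(K)-2\leq[K:K_1]\bigl(2g(K_1)-2+|Z_1|\bigr).
\]
In case (ii), we have $\lambda g(E_i)\leq(q+1)[E_i:\F_q(z)]$. In both cases $\gamma(\cK)<\infty$, and Theorem \ref{main} applies.
\end{proof}

Case (i) includes the unions of Hilbert class field towers of global function fields, and the fields obtained from $K_0$ by adjoining all roots of finitely many elements. It also includes $\bigcup_{p\nmid N}\overline{\F}_p(X(N))$ with $z=j$. Indeed, for $3\leq N_0\mid N$ and $p\nmid N$, the covering of modular curves $X(N)\to X(N_0)$ is tame and is branched only at the cusps.

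\subsection{Failure of Ampleness}

\begin{proposition}\label{ample}
Assume that $\gamma(\cK)<\infty$. Then no field $\cF$ with $\F_p(z)\subset\cF\subset\cK$ is ample.
\end{proposition}

\begin{proof}
Choose an integer $c\geq\max(1,\gamma(\cK))$. Let $s$ be an unknown with $\pi(s)\pi(s+z^2)\neq0$. Impose the Artin--Schreier equations expressing \eqref{orbiteq} for the two pairs $(z,s)$ and $(z+z^2,s+z^2)$. They define a finite \'etale covering $C$ of an open subset of the $s$-line over $\F_p(z)$. Thus $C$ is a smooth curve, and it has a rational point over $s=z$.

The element $z+z^2$ is not a $p$-th power in any finite separable extension of $k(z)$, so its height there is $2\deg z$. By Proposition \ref{orbit}, every $\cF$-point of $C$ satisfies
\[
s=z^{p^n},\qquad z^{p^n}+z^2=z^{p^m}+z^{2p^m}
\]
for some $m,n\in\Z$. Comparing monomials gives $2\in\{p^m,2p^m\}$. This leaves at most two values of $s$, so $C(\cF)$ is finite and nonempty.
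\end{proof}

\end{document}
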